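# A short proof that the weak Pinsker property fails for free groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bowen proved that free groups of sufficiently large rank have ergodic, essentially free actions without the weak Pinsker property. We give a short elementary proof, valid in every rank $r\ge2$. The action is Haar measure on an explicit linear code. Its entropy is positive because there are nine unknowns and eight equations per site. It has no nontrivial direct Bernoulli factor because $2\sqrt{15}<8$. A separate final section extends the result to every non-amenable sofic group, answering a question of Bowen.

## 1. Introduction

All actions are measure-preserving actions of countable groups on standard probability spaces. A *direct Bernoulli factor* of an action $X$ is a Bernoulli shift $B$ such that $X\cong B\times Y$ for some action $Y$. The action $X$ has the *weak Pinsker property* (WPP) with respect to a sofic approximation $\Sigma$ if, for every $\varepsilon>0$, there is such a splitting in which $Y$ has sofic entropy $h_\Sigma(Y)<\varepsilon$.

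**Previous results.** Austin [2] proved that free ergodic actions of amenable groups have the WPP.

Bowen [7, Theorem 1.1] proved that, for all sufficiently large $r$, the free group $F_r$ has a sofic approximation $\Sigma$ and an ergodic, essentially free action without the WPP with respect to $\Sigma$. His proof develops homological invariants of microstate spaces. It estimates them using several substantial theorems on independent sets in random regular graphs.

Austin, Bowen and Shriver [3] treated the free product of $d$ copies of $\mathbb Z/k\mathbb Z$, for $k>d\ge3$. They showed that Haar measure on a parity-check subshift has completely positive sofic entropy, has no nontrivial direct Bernoulli factor, and is not weakly contained in a Bernoulli shift. Their proof analyses random sofic approximations and random parity-check codes. Like Bowen's, it rules out the WPP by showing that microstate spaces shatter into well-separated clusters.

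**What is new.** Our main contribution is a short proof of the following statement, which contains Bowen's theorem.

**Theorem A.** *For every integer $r\ge2$ there are a sofic approximation $\Sigma$ to $F_r$ and an ergodic, essentially free action $X$ of $F_r$ such that $h_\Sigma(X)\ge\log17$ and $X$ has no nontrivial direct Bernoulli factor. In particular, $X$ does not have the WPP with respect to $\Sigma$.*

The last sentence follows from the first. In any splitting $X\cong B\times Y$ the Bernoulli shift $B$ is trivial, so $Y\cong X$ and $h_\Sigma(Y)\ge\log17$.

The simplification is that we exclude direct Bernoulli factors by an $L^2$ estimate that involves no finite models (Section 2). The sofic approximation is then needed only to make the entropy positive, and for this it suffices to count periodic points (Section 3). The proof uses no random graphs, moment computations, concentration inequalities or geometry of microstate spaces. From entropy theory it needs only the definition of $h_\Sigma$ and its invariance under isomorphism.

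Section 4, which is not needed for Theorem A, uses the same estimate to answer Question 8 of [7, §9].

**Theorem B.** *Every countable non-amenable sofic group has a sofic approximation $\Sigma$ and a mixing, essentially free action with positive $\Sigma$-entropy and no nontrivial direct Bernoulli factor. This action does not have the WPP with respect to $\Sigma$.*

**Sources of ideas.** Using Haar measure on a linear code is the idea of [3]. Our code is a Tanner code [13], and inequality (1) below is the Sipser–Spielman distance estimate [12], carried out on a probability space. Resampling a Bernoulli factor appears in [1, 7], and playing a deformation against a spectral gap is the strategy of Popa [11]. The periodic-point arguments follow [4, 6, 8]. We prove the versions that we use.

**Notation.** A group $\Gamma$, with identity $e$, acts on $A^\Gamma$ by $(gx)_h=x_{g^{-1}h}$. Its left regular representation is $\lambda$. For $X\subset A^\Gamma$ and $U\subset\Gamma$, the set of restrictions to $U$ of points of $X$ is $X|_U$.

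## 2. An obstruction to direct Bernoulli factors

**Proposition 1.** *Let $(s_i)_{i\in I}$ be a finite family in a countable group $\Gamma$, and put $\rho=\|\sum_{i\in I}\lambda(s_i)\|$. Let $A$ be a finite abelian group, and let $X\le A^\Gamma$ be a closed invariant subgroup with Haar measure $\mu$. Suppose that:*

*(a) every nontrivial character of $X$ has finite stabilizer in $\Gamma$;*

*(b) for some $d>\rho$, every $x\in X$ with $x_e\ne0$ has $x_{s_i}\ne0$ for at least $d$ indices $i$.*

*Then $(X,\mu)$ has no nontrivial direct Bernoulli factor.*

*Proof.* Let $\Phi:(K,\kappa)^\Gamma\times(Y,\nu)\to(X,\mu)$ be an isomorphism of actions. Consider the product action on
$$(\Omega,\mathbb P)=(X,\mu)\times(K\times[0,1],\ \kappa\times\mathrm{Leb})^\Gamma .$$

*Step 1: a spectral bound.* Fix an orthonormal basis of $L^2(K\times[0,1])$ containing $1$. Then $L^2(\Omega)$ has an orthonormal basis consisting of the products $\chi\otimes\bigotimes_{g\in\Gamma}f_g$. Here $\chi$ is a character of $X$, each $f_g$ lies in the fixed basis, and $f_g=1$ for all but finitely many $g$.

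The group $\Gamma$ permutes these products. The stabilizer of a product fixes $\chi$ and preserves the finite set $\{g:f_g\ne1\}$. By (a), it is therefore finite unless the product is $1$.

Thus the space of mean-zero functions is a direct sum of representations $\ell^2(\Gamma/H)$ with $H$ finite, and each of these embeds in $\ell^2(\Gamma)$. Hence the operator
$$Mf(\omega)=\sum_{i\in I}f(s_i^{-1}\omega)$$
has norm at most $\rho$ on mean-zero functions.

*Step 2: a nonzero equivariant codeword cannot be sparse.* Let $z:\Omega\to X$ be measurable and equivariant. Put $D=\{\omega:z(\omega)_e\ne0\}$ and $p=\mathbb P(D)$. Since $z(s_i^{-1}\omega)_e=z(\omega)_{s_i}$, hypothesis (b) gives $M1_D\ge d$ on $D$. Therefore
$$dp\le\langle M1_D,1_D\rangle=|I|p^2+\langle M(1_D-p),\,1_D-p\rangle\le|I|p^2+\rho p.\tag{1}$$
So either $p\ge(d-\rho)/|I|$ or $p=0$. In the second case $z=0$ almost surely, by equivariance.

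*Step 3: resampling gives sparse codewords.* Write $\omega=(x,(b'_g,u_g)_{g\in\Gamma})$ and $x=\Phi(b,y)$. For $0<t<1$, put $b^t_g=b'_g$ if $u_g<t$, and $b^t_g=b_g$ otherwise. Then $(b^t,y)$ has the same law as $(b,y)$, so
$$z^t=\Phi(b,y)-\Phi(b^t,y)$$
is an almost everywhere defined equivariant map $\Omega\to X$.

Given $\delta>0$, there is a finite $U\subset\Gamma$ such that $\Phi(b,y)_e$ agrees with a function of $(b|_U,y)$ outside a set of measure at most $\delta$. Hence $\mathbb P(z^t_e\ne0)\le2\delta+t|U|$. It follows that $\mathbb P(z^t_e\ne0)\to0$ as $t\to0$.

By Step 2, for some $t>0$ we have $z^t=0$ almost surely. Since $\Phi$ is injective on a conull set, $b^t=b$ almost surely. This forces $\kappa$ to be a point mass. ∎

## 3. Proof of Theorem A

### 3.1. The example

Let $\Gamma=F_r$ have free generators $a_1,\dots,a_r$. Choose $s_1,\dots,s_8\in\Gamma$ that freely generate a subgroup, for instance $s_i=a_1^ia_2a_1^{-i}$. Define $s_{-i}=s_i^{-1}$. The graph with vertex set $\Gamma$ and edges $\{g,gs_i\}$ is a forest of $16$-regular trees, and left multiplication preserves it.

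Identify $I=\{\pm1,\dots,\pm8\}$ with the nonzero elements of the field $\mathbb F_{17}$. Let $A$ be the $9$-dimensional space of polynomials over $\mathbb F_{17}$ of degree at most $8$. Let $X$ be the set of $x\in A^\Gamma$ such that
$$x_g(i)=x_{gs_i}(-i)\qquad\text{for all }g\in\Gamma,\ i\in I.\tag{2}$$
The pairs $(g,i)$ and $(gs_i,-i)$ give the same equation, so there is one equation for each edge. The set $X$ is a closed invariant subgroup of $A^\Gamma$. It contains every configuration equal to a single constant polynomial at all vertices. Let $\mu$ be its Haar measure.

A nonzero element of $A$ has at most $8$ roots, so it is nonzero at $8$ or more of the $16$ points of $I$. By (2), if $x_e\ne0$ then $x_{s_i}\ne0$ for at least $8$ indices $i$.

The operator $\sum_i\lambda(s_i)$ is the adjacency operator of a $16$-regular forest, so Kesten's bound [10] gives
$$\rho\le2\sqrt{15}<8.$$
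To prove this bound, orient the forest so that each vertex has one parent and $15$ children. Then sum the inequality $2|f(u)f(v)|\le15^{-1/2}|f(u)|^2+15^{1/2}|f(v)|^2$ over all parent–child pairs $(u,v)$.

Thus hypothesis (b) of Proposition 1 holds with $d=8$.

### 3.2. Characters, ergodicity and freeness

**Lemma 2.** *No $g\ne e$ fixes a nontrivial character of $X$.*

*Proof.* Suppose $g\ne e$ fixes the character $\chi$. By continuity, $\chi$ depends only on the coordinates in some finite set $U$. Enlarge $U$, keeping it finite, so that its intersection with each tree is connected or empty.

Since $g$ has infinite order, some translate $U'=g^nU$ avoids $U$ and all neighbours of $U$. Since $g$ fixes $\chi$, the character $\chi$ also depends only on the coordinates in $U'$. Given $x\in X$, we will find $y\in X$ with $y=x$ on $U$ and $y=0$ on $U'$. Then $\chi(x)=\chi(y)=\chi(0)=1$, as required.

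Define $y$ one tree at a time. If the tree misses $U'$, take $y=x$ on it. If it meets $U'$ but misses $U$, take $y=0$.

If the tree meets both sets, some vertex $v\notin U\cup U'$ separates them. Say that its part of $U$ lies in the branch at $v$ through $vs_i$, and its part of $U'$ lies in the branch through $vs_j$, where $j\ne i$. Choose $y_v\in A$ with $y_v(i)=x_v(i)$ and $y_v(j)=0$. Put $y=x$ on the branch through $vs_i$. For each $k\ne i$, let $y$ equal the constant polynomial $y_v(k)$ throughout the branch through $vs_k$. Then (2) holds on every edge, and $y$ has the required values. ∎

This gives hypothesis (a). By Proposition 1, $(X,\mu)$ has no nontrivial direct Bernoulli factor.

Now let $g\ne e$. By Lemma 2, each nontrivial character has an infinite $\langle g\rangle$-orbit. Expanding in characters shows that every $g$-invariant $L^2$ function is constant. So $g$ acts ergodically, and hence so does $\Gamma$.

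The fixed-point set of $g$ is $g$-invariant, so it is null or conull. It is not conull, because $X\ne\{0\}$ and so the identity map of $X$ is not ergodic. Thus the action is essentially free.

### 3.3. Entropy

We recall the definitions. A *sofic approximation* is a sequence $\Sigma$ of maps $\sigma_n:\Gamma\to\mathrm{Sym}(V_n)$, with $V_n$ finite, that has the following property. For all $f,g,h\in\Gamma$ with $f\ne e$, all but $o(|V_n|)$ points $v$ satisfy $\sigma_n(gh)v=\sigma_n(g)\sigma_n(h)v$ and $\sigma_n(f)v\ne v$.

For $\xi\in A^{V_n}$, define the *pullback names* and the *empirical measure* by
$$\Pi_v\xi=\big(\xi(\sigma_n(g)^{-1}v)\big)_{g\in\Gamma}\in A^\Gamma,\qquad P_\xi=\frac1{|V_n|}\sum_{v\in V_n}\delta_{\Pi_v\xi}.$$
Then
$$h_\Sigma(\mu)=\inf_{\mathcal O}\limsup_{n\to\infty}\frac1{|V_n|}\log\#\{\xi\in A^{V_n}:P_\xi\in\mathcal O\},$$
where $\mathcal O$ ranges over weak\* neighbourhoods of $\mu$. This is an isomorphism invariant [5, 9].

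The next lemma is standard and holds for any sofic group and any finite alphabet.

**Lemma 3.** *Let $\mu$ be an ergodic invariant measure on $A^\Gamma$, and let $C_n\subset A^{V_n}$ be nonempty. If the average of $P_\xi$ over $\xi\in C_n$ tends to $\mu$, then $h_\Sigma(\mu)\ge\limsup_n|V_n|^{-1}\log|C_n|$.*

*Proof.* Choose $\xi$ uniformly from $C_n$. Limits of empirical measures are invariant, because the $\sigma_n$ are asymptotically multiplicative. So any subsequential limit of the law of $P_\xi$ is carried by invariant measures and has barycentre $\mu$. Ergodic measures are extreme, so this limit is the point mass at $\mu$. Hence, for each $\mathcal O$ and all large $n$, at least half of the $\xi\in C_n$ satisfy $P_\xi\in\mathcal O$. ∎

We return to the example and show that its periodic points are dense.

**Lemma 4.** *Let $U$ be a ball about $e$ in the word metric of $a_1,\dots,a_r$, large enough to contain every $s_i$. There is a finite-index subgroup $H\le\Gamma$ such that every element of $X|_U$ extends to an $H$-fixed point of $X$.*

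*Proof.* Put $Q=X|_U$, a finite group. For a generator $a$, put $J=U\cap aU$. Since $X$ is invariant, both homomorphisms
$$w\mapsto(w_h)_{h\in J}\qquad\text{and}\qquad w\mapsto(w_{a^{-1}h})_{h\in J}$$
map $Q$ onto $X|_J$. All their fibres therefore have the same size. Matching the fibres gives a permutation $\pi_a$ of $Q$ such that
$$(\pi_aw)_h=w_{a^{-1}h}\qquad\text{whenever }h,\,a^{-1}h\in U.\tag{3}$$
As $\Gamma$ is free, these permutations extend to a homomorphism $\pi:\Gamma\to\mathrm{Sym}(Q)$. Inverting $\pi_a$ shows that (3) also holds when $a$ is the inverse of a generator.

For $w\in Q$, define $\tilde w\in A^\Gamma$ by $\tilde w_g=(\pi_g^{-1}w)_e$. Then $g\tilde w=\widetilde{\pi_gw}$, so $\tilde w$ is fixed by $H=\ker\pi$.

We claim that $\tilde w_g=w_g$ for all $w\in Q$ and $g\in U$. This is clear for $g=e$. If $g=ah$ is a reduced word with first letter $a$, then induction on length and (3) give
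$$\tilde w_{ah}=(\widetilde{\pi_{a^{-1}}w})_h=(\pi_{a^{-1}}w)_h=w_{ah}.$$

Finally, every translate $g\tilde w$ restricts on $U$ to $\pi_gw\in Q$, so it satisfies the equations (2) at the vertex $e$. Hence $\tilde w\in X$. ∎

Let $\Gamma_n$ be the intersection of all subgroups of $\Gamma$ of index at most $n$. These subgroups are normal and of finite index. They decrease to $\{e\}$, since free groups are residually finite. So the translation actions on $V_n=\Gamma/\Gamma_n$ form a sofic approximation $\Sigma$.

Let $X_n$ be the group of $\Gamma_n$-fixed points of $X$. It is the solution space of $8|V_n|$ homogeneous linear equations in $9|V_n|$ unknowns. Therefore
$$|X_n|\ge17^{|V_n|}.$$

By Lemma 4, for each finite $U$ the restriction homomorphism $X_n\to X|_U$ is onto for all large $n$. It then sends the uniform measure to the uniform measure. So the uniform measures on $X_n$ converge to $\mu$.

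Identify $x\in X_n$ with the labelling $\xi\in A^{V_n}$ given by $\xi(g\Gamma_n)=(gx)_e$. Then $\Pi_{g\Gamma_n}\xi=gx$. Since $X_n$ is $\Gamma$-invariant, the average of $P_\xi$ over $X_n$ is the uniform measure on $X_n$. Lemma 3 now gives $h_\Sigma(\mu)\ge\log17$. This completes the proof of Theorem A. ∎

## 4. Extension to all non-amenable sofic groups

We now prove Theorem B. Let $\Gamma$ be countable, sofic and non-amenable. Lemmas 2 and 4 used freeness of the group. In their place, we add linear equations to (2) for as long as the dimension count survives.

### 4.1. The construction

By Kesten's criterion [10], non-amenability gives a finite symmetric set $S\subset\Gamma$ with $\|\sum_{s\in S}\lambda(s)\|<|S|$. For a large $k$, list each of the $|S|^k$ products of $k$ elements of $S$ twice. This gives $s_1,\dots,s_m$ with $m$ even and $\|\sum_{i=1}^m\lambda(s_i)\|<m/4$. Put $s_{-i}=s_i^{-1}$ and $I=\{\pm1,\dots,\pm m\}$, so that $\rho<m/2$.

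Take a prime $q>2m$ and regard $I$ as a subset of $\mathbb F_q$. Let $A$ be the space of polynomials over $\mathbb F_q$ of degree at most $3m/2$, and put
$$c=\dim A-m=m/2+1.$$

Let $L$ be the countable space of linear functionals $A^\Gamma\to\mathbb F_q$ that depend on finitely many coordinates. Given $\sigma:\Gamma\to\mathrm{Sym}(V)$, each $\phi\in L$ defines a linear map
$$\phi^\sigma:A^V\to\mathbb F_q^V,\qquad\phi^\sigma(\xi)=(\phi(\Pi_v\xi))_{v\in V}.$$
For finite $E\subset L$, put $C(E,\sigma)=\bigcap_{\phi\in E}\ker\phi^\sigma$. Along any sofic approximation, for fixed $\phi$ and $g$, all but $o(|V_n|)$ points $v$ satisfy
$$(\phi\circ g)(\Pi_v\xi)=\phi(\Pi_{\sigma_n(g)v}\xi)\qquad\text{for all }\xi.\tag{4}$$

Call a subset $N\subset L$ *admissible* if
$$\liminf_n\frac{\dim C(E,\sigma_n)}{|V_n|}\ge c$$
for every finite $E\subset N$ and every sofic approximation. Let $E_0$ consist of the functionals $x\mapsto x_e(i)-x_{s_i}(-i)$ for $1\le i\le m$. Counting equations shows that $E_0$ is admissible. By Zorn's lemma it lies in a maximal admissible set $N$. Maximality has the following consequence.

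> **(∗)** For each $\phi\in L\setminus N$ there are $\varepsilon>0$ and a sofic approximation such that, for every finite $E\subset N$, the map $\phi^{\sigma_n}$ has rank at least $\varepsilon|V_n|$ on $C(E,\sigma_n)$ for all large $n$.

Indeed, $N\cup\{\phi\}$ is not admissible. Passing to a subsequence, we obtain a sofic approximation, a finite $E'\subset N$ and $\varepsilon>0$ with $\dim C(E'\cup\{\phi\},\sigma_n)\le(c-2\varepsilon)|V_n|$. But $\dim C(E\cup E',\sigma_n)\ge(c-\varepsilon)|V_n|$ for large $n$. Rank–nullity on this subspace of $C(E,\sigma_n)$ gives (∗).

If $\phi$ is a linear combination of translates of members of a finite set $E\subset N$, then (4) shows that $\phi^{\sigma_n}$ has rank $o(|V_n|)$ on $C(E,\sigma_n)$. So $\phi\in N$ by (∗). Thus $N$ is an invariant linear subspace of $L$. Define
$$X=\{x\in A^\Gamma:\phi(x)=0\text{ for all }\phi\in N\},$$
with Haar measure $\mu$. By Pontryagin duality, the characters of $X$ are the restrictions of the functions $\chi_\phi=\exp(2\pi\sqrt{-1}\,\phi/q)$, and $\chi_\phi$ is trivial on $X$ exactly when $\phi\in N$.

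Since $E_0\subset N$, every point of $X$ satisfies (2). So hypothesis (b) of Proposition 1 holds with $d=2m-3m/2=m/2$.

### 4.2. Characters, mixing and freeness

We use one more observation.

> **(∗∗)** Suppose $E$ contains $\phi\circ g-\phi$ for $k$ distinct elements $g$. Then, along any sofic approximation, $\phi^{\sigma_n}$ has rank at most $(1/k+o(1))|V_n|$ on $C(E,\sigma_n)$.

Indeed, by (4), for all but $o(|V_n|)$ points $v$, the $v$-coordinate of $\phi^{\sigma_n}$ agrees on $C(E,\sigma_n)$ with its coordinates at the $k$ distinct points $\sigma_n(g)v$. So at most $(1/k+o(1))|V_n|$ different coordinate functionals occur.

By (∗) and (∗∗), the stabilizer of a nontrivial character $\chi_\phi$ has at most $1/\varepsilon$ elements. This is hypothesis (a), so $X$ has no nontrivial direct Bernoulli factor. It also implies mixing: for nontrivial characters $\chi,\chi'$, we have $\langle\chi\circ g,\chi'\rangle=0$ for all but finitely many $g$.

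Next we show that the action is faithful. Put $\psi_i(x)=x_e(i)$ for $1\le i\le m$. The maps $\psi_i^\sigma$ are jointly injective on $C(E_0,\sigma)$. For if they all vanish at $\xi$, then each polynomial $\xi(v)$ vanishes at $1,\dots,m$. By the equations in $E_0$ it also vanishes at $-1,\dots,-m$, and so it is zero.

If some $g\ne e$ acted trivially on $X$, then
$$E=E_0\cup\{\psi_i\circ h-\psi_i:1\le i\le m,\ h\in\{e,g\}\}$$
would lie in $N$. Then (∗∗) with $k=2$ would give $\dim C(E,\sigma_n)\le(m/2+o(1))|V_n|$, contradicting admissibility. So the action is faithful, and in particular $X$ is infinite.

Essential freeness follows by a standard argument (compare [14]). Suppose the fixed-point set of $g$ has measure $\alpha>0$. Choose a finite $U\subset\Gamma$ with $\#(X|_U)>1/\alpha$. By mixing,
$$\mu\{x:(hx)|_U=x|_U\}\longrightarrow\frac1{\#(X|_U)}<\alpha\qquad\text{as }h\to\infty.$$
Every conjugate of $g$ fixes a set of measure $\alpha$, so $g$ has finitely many conjugates. Its centralizer is therefore infinite. The centralizer preserves the fixed-point set of $g$, so mixing gives $\alpha=1$. This set is closed and $\mu$ has full support, so $g$ acts trivially. Hence $g=e$.

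### 4.3. Entropy

Let $\theta(\phi,E,\sigma)$ be the fraction of points $v\in V$ for which $\xi\mapsto\phi(\Pi_v\xi)$ vanishes identically on $C(E,\sigma)$. Let $\sigma\times\sigma'$ denote the diagonal product on $V\times V'$. Both $C(E,\sigma)$ and $C(E,\sigma')$ pull back into $C(E,\sigma\times\sigma')$ under the coordinate projections. Hence
$$\theta(\phi,E,\sigma\times\sigma')\le\theta(\phi,E,\sigma)\,\theta(\phi,E,\sigma').\tag{5}$$
Also, a termwise product of finitely many sofic approximations is a sofic approximation.

Choose finite sets $L_n$ increasing to $L$, and put $E_n=L_n\cap N$ for $n\ge1$. Fix $n$. For each $\phi\in L_n\setminus N$, statement (∗) gives a sofic approximation along which $\theta(\phi,E_n,\cdot)$ is eventually bounded away from $1$. Take a product of sufficiently many copies of these approximations, and let $\tau_n:\Gamma\to\mathrm{Sym}(W_n)$ be a sufficiently late term of the product. (If $L_n\subset N$, use any sofic approximation.) By (5) and admissibility, we can arrange that
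$$\theta(\phi,E_n,\tau_n)\le\frac1n\quad\text{for all }\phi\in L_n\setminus N,\qquad\dim C(E_n,\tau_n)\ge\Big(c-\frac1n\Big)|W_n|.$$
Choosing the terms late enough also makes $\Sigma=(\tau_n)$ a sofic approximation.

The average of $\int\chi_\phi\,dP_\xi$ over $\xi\in C(E_n,\tau_n)$ equals $\theta(\phi,E_n,\tau_n)$. This tends to $1$ if $\phi\in N$ and to $0$ otherwise. These limits are the Fourier coefficients of $\mu$, so the average of $P_\xi$ tends to $\mu$. Lemma 3 gives $h_\Sigma(\mu)\ge c\log q>0$. This proves Theorem B. ∎
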